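\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\bR}{{\mathbb{R}}}
\newcommand{\rest}{\restriction}
\newcommand{\powerset}{{\wp}}
\newcommand{\cf}{{\rm cf}}
\newcommand{\WF}{{\rm WF}}
\newcommand{\U}{{\mathcal{U}}}
\renewcommand{\models}{\vDash}
\def\k{\kappa}
\def\l{\lambda}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{{\it Proof.}}{\nopagebreak\mbox{}{\hfill$\square$}\par\bigskip}

\title{Under $AD+DC_{\mathbb{R}}$, $AD^+$ can fail only at a regular cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This paper proves the following theorem about the gap between $AD$ and $AD^+$.

\begin{theorem}\label{main} Assume $ZF+AD+DC_{\bR}$, and let $\k$ be the supremum of the Suslin cardinals. If $\k<\Theta$ and $\k$ is singular, then $\k$ is a Suslin cardinal. Consequently, if $AD^+$ fails, then $\k$ is a regular cardinal below $\Theta$.
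\end{theorem}

The axiom $AD^+$ is the conjunction of $DC_\bR$, ordinal determinacy, and the statement that every set of reals is $\infty$-Borel. Much of descriptive inner model theory is developed under it. An example is the capturing theorem with which Sargsyan \cite{Sar} builds universally Baire representations from $AD_\bR$. Woodin conjectured that $AD$ implies $AD^+$ (see \cite{DIMT}).

Under $DC_\bR$, the work of Steel and Woodin reduces the conjecture to one question: if the supremum $\k$ of the Suslin cardinals is below $\Theta$, is it a Suslin cardinal? The answer is easily yes when $\cf(\k)=\omega$, because countably many trees can be chosen at once. For larger cofinalities no such choice is available, and as far as we know even the case $\cf(\k)=\omega_1$ was open. Theorem \ref{main} settles every singular cofinality. It also strengthens Woodin's theorem that a failure of $AD^+$ yields an inner model of $AD_\bR$: that model satisfies ``$\Theta$ is regular'' (Corollary \ref{theta regular}). We do not prove the whole conjecture, since our argument does not apply when $\k$ is regular.

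The proof uses no inner model theory. From a singular counterexample we build a Suslin and co-Suslin subset of $\l^\omega\times\bR$, for some $\l<\k$, that encodes sets of reals of unbounded Wadge rank below $\k$ (Theorem \ref{reading}). We then show that any Suslin and co-Suslin subset of $\l^\omega\times\bR$ factors through a continuous map from $\l^\omega$ to the reals (Theorem \ref{invariance}). Together these give a Suslin set of reals that is too complicated to exist. The second step is the main new point. Its role resembles that of condensing sets in the core model induction (see \cite{LSA}).

\section{Suslin cardinals}

The results quoted in this section are known. Our general references are \cite{Jackson}, \cite{Larson} and \cite{Mos}.

We write $\bR$ for $\omega^\omega$ and identify $\bR^\omega$ with $\bR$. If $X$ is well-orderable, a subset of $X^\omega$ is \textit{Suslin} if it is the projection $p[T]$ of a tree $T$ on $X\times\gamma$ for some ordinal $\gamma$. In this case it is \textit{$\gamma$-Suslin}. The same definitions apply to subsets of $X^\omega\times\bR$. A \textit{Suslin cardinal} is an infinite $\gamma$ such that some set of reals is $\gamma$-Suslin but not $\gamma'$-Suslin for any $\gamma'<\gamma$.

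We use the following consequences of $AD$ freely.
\begin{itemize}
\item Countable choice for reals holds, and well-orderable sets of reals are countable.
\item Every set of reals has the Baire property, and well-ordered unions of meager sets are meager.
\item The cone filter on the Turing degrees is a countably complete ultrafilter. If $\bR$ is partitioned into countably many pieces, one of them contains the branches of a pointed perfect tree.
\item The Coding Lemma holds.
\end{itemize}

\begin{theorem}[Steel--Woodin, Woodin; see {\cite[Theorem 7.2]{Ket}} and {\cite[\S 9.1]{Woodin}}]\label{closure} Assume $AD+DC_\bR$. The Suslin cardinals are closed below their supremum, and $AD^+$ holds if and only if they are closed below $\Theta$.
\end{theorem}

So the last sentence of Theorem \ref{main} follows from the one before it. Suppose that the supremum $\k$ of the Suslin cardinals is below $\Theta$ and is not a Suslin cardinal. Let $\Lambda$ be the class of Suslin sets of reals. Every member of $\Lambda$ is $\gamma$-Suslin for some $\gamma<\k$.

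By the Coding Lemma, trees on $\omega\times\k$ are coded by reals. Hence we can choose trees for countably many Suslin sets, and $\Lambda$ is closed under countable unions. It follows that $\cf(\k)>\omega$. Otherwise the disjoint union of a suitable sequence of Suslin sets would not be $\gamma$-Suslin for any $\gamma<\k$.

Let $B$ be a prewellordering of the reals of length $\k$. Then $\powerset(\k)\subseteq L(B,\bR)$. So $L(B,\bR)$ has the same Suslin sets and Suslin cardinals as $V$, and it computes $\cf(\k)$ correctly. It also satisfies $DC$ and ``$\Theta$ is regular''. To prove Theorem \ref{main} it is therefore enough to refute the following.

\medskip
\noindent $(*)$ \textit{$AD+DC+V=L(B,\bR)$ holds, the supremum $\k$ of the Suslin cardinals is below $\Theta$ and is not a Suslin cardinal, and $\omega<\cf(\k)<\k$.}
\medskip

We assume $(*)$ until the end of the proof of Theorem \ref{main}. The next theorem collects standard facts about a limit of Suslin cardinals. They do not depend on the singularity of $\k$.

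\begin{theorem}[Kechris, Martin, Solovay, Steel; see {\cite[\S\S 2, 3]{Jackson}}, \cite{KSS}, \cite{Steel}]\label{facts}\
\begin{enumerate}
\item $\Lambda$ is closed under continuous preimages, Boolean operations and real quantifiers. The Wadge ranks of its members have supremum $\k$.
\item Every set in $\Lambda$ has a scale in $\Lambda$, and every relation in $\Lambda$ has a uniformization in $\Lambda$.
\item Every proper Wadge initial segment of $\Lambda$ is contained in a pointclass that is contained in $\Lambda$ and closed under well-ordered unions.
\item There is a nonselfdual pointclass $\Gamma$ with the prewellordering property such that $\Gamma\cap\check\Gamma=\Lambda$.
\item For arbitrarily large $\l<\k$ there is a set $C\in\Lambda$ with a scale $(\varphi_n:n<\omega)$ in $\Lambda$ such that each $\varphi_n$ maps into $\l$ and $\varphi_0$ maps onto $\l$.
\end{enumerate}
\end{theorem}

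Fix $\l\geq\cf(\k)$, $C$ and $(\varphi_n:n<\omega)$ as in clause 5. For $w\in C$, write $|w|=\varphi_0(w)$.

\begin{lemma}\label{sequence} There is a sequence $(P_\xi:\xi<\l)$ of sets in $\Lambda$ whose Wadge ranks are cofinal in $\k$.
\end{lemma}
\begin{proof} Let $\Gamma$ be as in clause 4. Take $P\in\Gamma\setminus\Lambda$ and a $\Gamma$-norm $\psi$ on $P$. The sets $\{x\in P:\psi(x)\leq\psi(y)\}$, for $y\in P$, form a well-ordered family of sets in $\Lambda$ with union $P$. By clause 3, their Wadge ranks are cofinal in $\k$. Since $\cf(\k)\leq\l$, we can extract a sequence of length $\l$ with the same property.
\end{proof}

We fix such a sequence. A countable set $\sigma\subseteq\l$ is \textit{honest} if for every $\xi\in\sigma$ there is $w\in C$ such that $|w|=\xi$ and $\varphi_n(w)\in\sigma$ for all $n$.

\begin{theorem}\label{lambda}\
\begin{enumerate}
\item (Kechris--Woodin, \cite{KW}) There is a Lipschitz function $F:\l^\omega\to\bR$ such that whenever $f\in\l^\omega$ has honest range and $\xi\in rng(f)$, we have $F(\langle\xi\rangle^\frown f)\in C$ and $|F(\langle\xi\rangle^\frown f)|=\xi$.
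\item (Harrington--Kechris, Woodin, \cite{HK}, \cite{Woodin83}) As $\l$ is below a Suslin cardinal, there is a countably complete normal fine ultrafilter $\U$ on $\powerset_{\omega_1}(\l)$.
\item (Kechris--Kleinberg--Moschovakis--Woodin, \cite{KKMW}; see also \cite[\S 2]{Jackson}) Every game of length $\omega$ on $\l$ whose payoff is a Suslin and co-Suslin subset of $\l^\omega$ is determined.\footnote{The trees may always be taken on an ordinal below $\Theta$. Keep only the ordinals that occur in leftmost branches, and note that $\l^\omega$ is a surjective image of $\bR$.}
\end{enumerate}
\end{theorem}

We write $\forall^*\sigma$, or ``for almost all $\sigma$'', for the quantifier given by $\U$. By normality and fineness, almost all $\sigma$ are infinite, honest, and closed under any given function from $\l^{<\omega}$ to $\l$.

Define $c:\l^\omega\to\bR^\omega$ by $c(f)_n=F(\langle f(n)\rangle^\frown f)$. It has two properties that we need.
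\begin{enumerate}
\item[(c1)] For all $n,k$ there is $l$ such that $c(f)_n(k)$ depends only on $f\rest l$.
\item[(c2)] If $rng(f)$ is honest, then $c(f)_n\in C$ and $|c(f)_n|=f(n)$ for all $n$.
\end{enumerate}

Consider a relation whose arguments range over $\bR$, $\l$, $\l^{<\omega}$ and $\l^\omega$. We say it is \textit{in $\Lambda$ in the codes} if replacing each ordinal by its codes in $C$ gives a set in $\Lambda$. Such relations are closed under Boolean operations, countable unions, and quantification over each of these four domains.

By the Coding Lemma there is a surjection $z\mapsto X_z$ from $\bR$ onto $\powerset(\l^{<\omega})$ such that the relation $p\in X_z$ is in $\Lambda$ in the codes. Let $\tau_z(p)$ be the least $\alpha$ such that $p^\frown\langle\alpha\rangle\in X_z$, or $0$ if there is none. Every function from $\l^{<\omega}$ to $\l$ is some $\tau_z$, and the relation $\tau_z(p)=\alpha$ is in $\Lambda$ in the codes.

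\section{Towers of measures}

For $\theta<\Theta$, let $M_\theta$ be the set of countably complete ultrafilters on the sets $\theta^n$, $n<\omega$. By a theorem of Kunen (see \cite{Larson}) they are all ordinal definable, so $M_\theta$ is well-orderable.

A \textit{tower} is a sequence $(m_n:n<\omega)\in M_\theta^\omega$ such that each $m_n$ is on $\theta^n$ and $m_{n+1}$ projects to $m_n$. It is \textit{countably complete} if whenever $Y_n\in m_n$ for all $n$, there is $b\in\theta^\omega$ with $b\rest n\in Y_n$ for all $n$. Let $\WF_\theta\subseteq M_\theta^\omega$ be the set of countably complete towers. This section proves the following.

\begin{theorem}\label{towers} $\WF_\theta$ is a Suslin and co-Suslin subset of $M_\theta^\omega$.
\end{theorem}

The co-Suslin half is the Martin--Solovay construction. For the other half we use the familiar ultraproduct of trees.

\begin{lemma}\label{ultraproduct} Suppose $X$ is well-orderable, $\mathcal{W}$ is a countably complete ultrafilter on a set $I$, and $(T_a:a\in I)$ is a family of trees on $X\times\gamma$. Then $\{g\in X^\omega:\{a:g\in p[T_a]\}\in\mathcal{W}\}$ is Suslin.
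\end{lemma}
\begin{proof} By $DC$, the ultrapower $\gamma^I/\mathcal{W}$ is well-ordered. Let $T$ consist of the pairs $(p,\langle[f_0],\dots,[f_{n-1}]\rangle)$ such that $(p,\langle f_0(a),\dots,f_{n-1}(a)\rangle)\in T_a$ for $\mathcal{W}$-almost all $a$.

If $g\in p[T_a]$ for almost all $a$, the leftmost branches above $g$ give a branch of $T$ above $g$. Conversely, given a branch of $T$ above $g$, choose representatives of its coordinates. By countable completeness they give a branch of $T_a$ above $g$ for almost all $a$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{towers}.} Fix a surjection $z\mapsto Y_z$ from $\bR$ onto $\powerset(\theta^{<\omega})$. For a Turing degree $d$ and a measure $m$ on $\theta^n$, let $m[d]$ be the intersection of $\theta^n$ with all sets $Y_z\cap\theta^n\in m$ such that $z\leq_Td$. Then $m[d]\in m$.

Let $W_d$ be the set of towers $(m_n)$ for which some $b\in\theta^\omega$ satisfies $b\rest n\in m_n[d]$ for all $n$. It is the projection of a tree defined from $d$. A countably complete tower belongs to every $W_d$. If a tower is not countably complete, choose real codes for a sequence of sets witnessing this. The tower is outside $W_d$ whenever $d$ computes these codes. Thus $\WF_\theta$ is the set of sequences that belong to $W_d$ for a cone of $d$, and it is Suslin by Lemma \ref{ultraproduct}.

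The sequences that are not towers form an open set. For a tower $(m_n)$, let $j_n$ be the natural map from the ultrapower of $\theta^+$ by $m_n$ to its ultrapower by $m_{n+1}$. The tower fails to be countably complete if and only if there are $\alpha_n$ in these ultrapowers with $\alpha_{n+1}<j_n(\alpha_n)$ for all $n$.

Indeed, a witness to the failure gives a well-founded tree on $\theta$ whose $n$th level is in $m_n$, and its rank function represents such $\alpha_n$. Conversely, if $f_n$ represents $\alpha_n$, then the sets $\{s\in\theta^{n+1}:f_{n+1}(s)<f_n(s\rest n)\}$ witness the failure. So the complement of $\WF_\theta$ is Suslin. \hfill$\square$\par\bigskip

A \textit{system for} $P\subseteq\bR$ is a function $s\mapsto m_s$ from $\omega^{<\omega}$ to some $M_\theta$ such that for all $x$,
\[x\in P\iff(m_{x\rest n}:n<\omega)\in\WF_\theta.\]
Martin and Steel \cite{MS} showed, under $AD+DC$, that every Suslin and co-Suslin set of reals is homogeneously Suslin. Hence every set in $\Lambda$ has a system. Since $\Theta$ is regular, there is one $\theta<\Theta$ such that every $P_\xi$ has a system with values in $M_\theta$. We fix this $\theta$ and drop it from the notation.

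\section{Reading the sets $P_\xi$ generically}

For $q\in\l^{<\omega}$, let $N_q=\{h\in\l^\omega:q\subseteq h\}$. A set $D\subseteq\l^{<\omega}$ is \textit{dense below} $q$ if every extension of $q$ has an extension in $D$. We call $G\subseteq\l^\omega$ \textit{comeager in} $N_q$ if there are sets $D_n$, $n<\omega$, each dense below $q$, such that $G$ contains every $h\in N_q$ that has an initial segment in each $D_n$. Two sets that are comeager in $N_q$ have a common element. For countable $\sigma$, category in $\sigma^\omega$ has its usual meaning.

Here is the goal of this section.

\begin{theorem}\label{reading} There is a Suslin and co-Suslin set $A\subseteq\l^\omega\times\bR$ such that for all $\xi<\l$ and $x\in\bR$,
\[x\in P_\xi\iff\{h:(h,x)\in A\}\text{ is comeager in }N_{\langle\xi\rangle}.\]
\end{theorem}

We cannot choose a system for each $P_\xi$, but we can choose one for each code of $\xi$. Following \cite{KW}, we apply this choice to generic codes. The next lemma passes from countable subsets of $\l$ to $\l$ itself. It adapts the proof that universally Baire sets have the Baire property \cite{FMW}.

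\begin{lemma}\label{transfer} Suppose $q\in\l^{<\omega}$ and $(T_\sigma:\sigma\in\powerset_{\omega_1}(\l))$ is a family of trees on $\l\times\gamma$. Assume that for almost all $\sigma$, the set $p[T_\sigma]\cap\sigma^\omega$ is comeager in $N_q\cap\sigma^\omega$. Then $\{h:\forall^*\sigma\,(h\in p[T_\sigma])\}$ is comeager in $N_q$.
\end{lemma}
\begin{proof} Say that $p\in\sigma^{<\omega}$ \textit{settles $n$ at $\sigma$ with value $b\in\gamma^n$} if the following hold: $p\supseteq q$, $lh(p)\geq n$, and for comeager many $h\in N_p\cap\sigma^\omega$ the leftmost branch of $T_\sigma$ above $h$ exists and begins with $b$.

Let $\sigma$ be as in the hypothesis. Well-ordered unions of meager sets are meager, and all subsets of $\sigma^\omega$ have the Baire property. So every extension of $q$ in $\sigma^{<\omega}$ has a further extension that settles $n$ at $\sigma$. Put
\[D_n=\{p\in\l^{<\omega}:\forall^*\sigma\,(p\text{ settles $n$ at }\sigma)\}.\]
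Given $p\supseteq q$, almost every $\sigma$ has a least $p'\supseteq p$ in $\sigma^{<\omega}$ that settles $n$ at $\sigma$. By normality and countable completeness, $p'$ is the same for almost all $\sigma$. Thus $D_n$ is dense below $q$.

Suppose $h\rest k_n\in D_n$ for all $n$. For almost all $\sigma$ and every $n$, the sequence $h\rest k_n$ settles $n$ at $\sigma$, say with value $b_n$. Fix such a $\sigma$. The basic open sets determined by the $h\rest k_n$ are nested, so any two of the corresponding comeager sets meet. Hence the $b_n$ are pairwise compatible. Also $(h\rest n,b_n)\in T_\sigma$, because $k_n\geq n$. So $\bigcup_nb_n$ is a branch of $T_\sigma$ above $h$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{reading}.} We first find a function $w\mapsto m^w$ on $C$ such that $m^w$ is a system for $P_{|w|}$ with values in $M$. As $V=L(B,\bR)$, there is a surjection $\Phi:Ord\times\bR\to V$ definable from $B$. Let $\alpha_\xi$ be least such that $\Phi(\alpha_\xi,r)$ is such a system for $P_\xi$ for some $r$, and let $Z_\xi$ be the set of these $r$.

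The Coding Lemma gives a set $R\in\Lambda$ of pairs $(v,r)$ with $v\in C$ and $r\in Z_{|v|}$, such that every $\xi<\l$ is $|v|$ for some $(v,r)\in R$. The relation
\[w\in C\ \wedge\ \exists v\,(|v|=|w|\wedge(v,r)\in R)\]
is in $\Lambda$. Uniformize it by a function $w\mapsto r(w)$, and set $m^w=\Phi(\alpha_{|w|},r(w))$.

Let $\sigma$ be infinite and honest. Comeager many $h\in\sigma^\omega$ have range $\sigma$. For these $h$, (c2) shows that $m^{c(h)_0}$ is a system for $P_{h(0)}$. Say that $p\in\sigma^{<\omega}$ \textit{decides} $s\in\omega^{<\omega}$ if the function $h\mapsto m^{c(h)_0}_s$ is constant on a comeager subset of $N_p\cap\sigma^\omega$. Since $M$ is well-orderable, the conditions deciding $s$ are dense.

If an initial segment of $h\in\sigma^\omega$ decides $s$, let $m^{\sigma,h}_s$ be the corresponding constant value. Otherwise leave it undefined. There are only countably many pairs $(p,s)$, so
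\begin{equation}\label{generic}
\text{for comeager many }h\in\sigma^\omega,\quad m^{\sigma,h}=m^{c(h)_0}\text{ is a system for }P_{h(0)}.
\end{equation}

Let $A_\sigma$ be the set of $(h,x)\in\sigma^\omega\times\bR$ such that every $m^{\sigma,h}_{x\rest n}$ is defined and
\[(m^{\sigma,h}_{x\rest n}:n<\omega)\in\WF.\]
For all other $\sigma$, let $A_\sigma=\emptyset$.

Fix trees for $\WF$ and its complement, by Theorem \ref{towers}. From them and $\sigma$ we can define trees for $A_\sigma$ and for its complement in $\l^\omega\times\bR$. A branch of the first tree lists initial segments of $h$ deciding each $x\rest n$, the measures they decide, and a witness that the resulting sequence is in $\WF$. A branch of the second does one of three things:
\begin{itemize}
\item it witnesses that $h\notin\sigma^\omega$;
\item it names an $n$ such that no initial segment of $h$ decides $x\rest n$;
\item it lists the same data as a branch of the first tree, but with a witness for the complement of $\WF$.
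\end{itemize}
Now put
\[A=\{(h,x):\forall^*\sigma\,((h,x)\in A_\sigma)\}.\]
By Lemma \ref{ultraproduct}, $A$ and its complement are Suslin.

Fix $\xi$ and $x$. Suppose $x\in P_\xi$. By (\ref{generic}), for almost all $\sigma$ and comeager many $h\in N_{\langle\xi\rangle}\cap\sigma^\omega$ we have $(h,x)\in A_\sigma$. Lemma \ref{transfer} shows that $\{h:(h,x)\in A\}$ is comeager in $N_{\langle\xi\rangle}$. If $x\notin P_\xi$, the same argument applies to the trees for the complements of the $A_\sigma$. It shows that $\{h:(h,x)\notin A\}$ is comeager in $N_{\langle\xi\rangle}$, so $\{h:(h,x)\in A\}$ is not. \hfill$\square$\par\bigskip

\section{Countably many predicates decide membership}

\begin{definition} Let $d$ be a Turing degree and $g,g'\in\l^\omega$. We write $g\equiv_dg'$ if for all $n$ and all $z\leq_Td$,
\[g\rest n\in X_z\iff g'\rest n\in X_z.\]
\end{definition}

The central result of the paper is the next theorem. Note that it places no bound on the size of the trees for $A$.

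\begin{theorem}\label{invariance} Suppose $A\subseteq\l^\omega\times\bR$ is Suslin and co-Suslin. Then there is a Turing degree $d$ such that whenever $g\equiv_dg'$ and $x\in\bR$,
\[(g,x)\in A\iff(g',x)\in A.\]
\end{theorem}

We need to know that measures on $\l$ are simple. This goes back to Kunen and Kechris (see \cite{Kechris}). We include a proof.

\begin{lemma}\label{measures} If $\nu$ is a countably complete ultrafilter on $\l^n$, then
\[\{u:X_u\cap\l^n\in\nu\}\in\Lambda.\]
\end{lemma}
\begin{proof} For $p\in\l^n$ and $z\in\bR$, let $a(p,z)$ be the set of $e\in\omega$ such that the $e$th partial function $\{e\}^z$ recursive in $z$ is total and $p\in X_{\{e\}^z}$. For each $z$, the set $\{a(p,z):p\in\l^n\}$ is well-orderable, hence countable. The relation saying that a sequence lists this set is in $\Lambda$. So there is a function $z\mapsto(y_k(z):k<\omega)$ in $\Lambda$ that lists it for every $z$.

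Let $a(\nu,z)$ be the set of $e$ such that $\{e\}^z$ is total and $X_{\{e\}^z}\cap\l^n\in\nu$. By countable completeness, $a(\nu,z)=a(p,z)$ for some $p$. Thus $a(\nu,z)=y_k(z)$ for some $k$. There are a single $k$ and a pointed perfect tree $Q$ such that $a(\nu,z)=y_k(z)$ for all $z\in[Q]$. Every real is recursive in some branch of $Q$. Therefore $X_u\cap\l^n\in\nu$ if and only if there are $z\in[Q]$ and $e\in y_k(z)$ with $u=\{e\}^z$.
\end{proof}

The proof of Theorem \ref{invariance} begins by averaging canonical counterexamples over the degrees, in the manner of \cite{MW}. It ends with an integer game in which both players code strategies for games on $\l$. The idea of simulating ordinal games by integer games comes from \cite{HK}.

\bigskip
\noindent\textit{Proof of Theorem \ref{invariance}.} Suppose no degree works. Fix trees $U$ and $U'$ projecting to $A$ and its complement. For each $d$, consider the tuples $(g,g',x,b,b')$ such that
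\[g\equiv_dg',\qquad(g,x,b)\in[U],\qquad(g',x,b')\in[U'].\]
By assumption there are such tuples. They are the branches of a tree on a fixed well-ordered set, and this tree depends only on the degree $d$. Let $g_d$, $g'_d$ and $x_d$ be the first three coordinates of its leftmost branch.

Each digit of $x_d$ is constant on a cone, so there is $x$ with $x_d=x$ on a cone. Let $D=\{g:(g,x)\in A\}$. Then $D$ is Suslin and co-Suslin, and
\begin{equation}\label{split}
\text{for a cone of }d,\quad g_d\in D\ \text{ and }\ g'_d\notin D.
\end{equation}
Let $\nu_l$ be the set of $Y\subseteq\l^l$ such that $g_d\rest l\in Y$ for a cone of $d$. It is a countably complete ultrafilter. Every $Y$ is some $X_z$, and $g_d\equiv_dg'_d$. Hence
\begin{equation}\label{same}
\text{if $Y\in\nu_l$, then for a cone of }d,\quad g_d\rest l\in Y\ \text{ and }\ g'_d\rest l\in Y.
\end{equation}

Given $u,v\in\bR$ and $g\in\l^\omega$, define $f=f(u,v,g)\in\l^\omega$ by recursion:
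\[f(3n)=g(n),\quad f(3n+1)=\tau_u(f\rest(3n+1)),\quad f(3n+2)=\tau_v(f\rest(3n+2)).\]
For any $f\in\l^\omega$, write $f^0=(f(3n):n<\omega)$. Thus $f(u,v,g)^0=g$.

\medskip
\noindent\textit{Claim 1.} There is a function $t:\bR^2\to\bR^\omega$ with graph in $\Lambda$ such that for all $u,v$, for a cone of $d$,
\[c(f(u,v,g_d))=c(f(u,v,g'_d))=t(u,v).\]

\noindent\begin{proof} Fix $n,k$, and take $l$ as in (c1). The sequence $f(u,v,g)\rest l$ depends only on $u$, $v$ and $g\rest l$. So there is a function $e_{n,k}:\bR^2\times\l^l\to\omega$ such that
\[c(f(u,v,g))_n(k)=e_{n,k}(u,v,g\rest l).\]
Let $t(u,v)_n(k)$ be the value that $e_{n,k}(u,v,\cdot)$ takes on a set in $\nu_l$. The equalities in the claim follow from (\ref{same}) and the countable completeness of the cone filter.

The digit $c(f)_n(k)$ is a function of $f\rest l$ with countably many fibers, and each fiber is some $X_z$. The relation $\tau_z(p)=\alpha$ is in $\Lambda$ in the codes. Hence so is the graph of $e_{n,k}$. Now $t(u,v)_n(k)=i$ if and only if
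\[\exists z\,\big(X_z\cap\l^l\in\nu_l\ \wedge\ \forall p\in X_z\cap\l^l\ \,e_{n,k}(u,v,p)=i\big).\]
By Lemma \ref{measures} this relation is in $\Lambda$. Since $\Lambda$ is closed under countable unions and complements, the graph of $t$ is in $\Lambda$.
\end{proof}

Call $y\in\bR^\omega$ \textit{positive} if $y_n\in C$ for all $n$ and $(|y_{3n}|:n<\omega)\in D$. We make no claim about the complexity of the set of positive $y$. By (c2),
\begin{equation}\label{honest}
\text{if $rng(f)$ is honest, then}\quad c(f)\text{ is positive}\iff f^0\in D.
\end{equation}

\noindent\textit{Claim 2.} Suppose $Z\subseteq\bR^\omega$ is in $\Lambda$.
\begin{enumerate}
\item[(a)] If every member of $Z$ is positive, then there is $u$ such that for all $v$ and $g$, $c(f(u,v,g))\in Z$ implies $g\in D$.
\item[(b)] If no member of $Z$ is positive, then there is $v$ such that for all $u$ and $g$, $c(f(u,v,g))\in Z$ implies $g\notin D$.
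\end{enumerate}

\noindent\begin{proof} For (a), consider the following game on $\l$. Two players build $f\in\l^\omega$, one coordinate at a time. The first player chooses the coordinates $f(3n+1)$, and his opponent chooses all the others. The first player wins if
\[c(f)\notin Z\quad\text{or}\quad f^0\in D.\]
Both $Z$ and $D$ are Suslin and co-Suslin. By (c1), so is the payoff set. After inserting dummy moves to make the players alternate, clause 3 of Theorem \ref{lambda} shows that the game is determined.

The opponent has no winning strategy. Given any strategy for her, take an infinite honest $\sigma$ closed under it, and let the first player enumerate $\sigma$. The resulting $f$ has range $\sigma$. If $c(f)\in Z$, then $c(f)$ is positive, so $f^0\in D$ by (\ref{honest}). Thus the first player wins this play.

Hence the first player has a winning strategy, and it is $\tau_u$ for some $u$. Every $f(u,v,g)$ is a play according to $\tau_u$. This proves (a).

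For (b), let the first player choose the coordinates $f(3n+2)$, and let him win if $c(f)\notin Z$ or $f^0\notin D$. The argument is the same.
\end{proof}

Finally, consider the integer game in which I plays $u\in\bR$, II plays $v\in\bR$, and II wins if and only if $t(u,v)$ is positive. By $AD$ it is determined.

Suppose II has a winning strategy, and write $s(u)$ for her response to $u$. The set $Z=\{t(u,s(u)):u\in\bR\}$ is in $\Lambda$ by Claim 1, and all its members are positive. Take $u$ as in Claim 2(a), and let $v=s(u)$. For a cone of $d$,
\[c(f(u,v,g'_d))=t(u,v)\in Z,\]
and so $g'_d\in D$. This contradicts (\ref{split}).

Suppose I has a winning strategy, and write $s(v)$ for his play against $v$. The set $Z=\{t(s(v),v):v\in\bR\}$ is in $\Lambda$ and has no positive member. Take $v$ as in Claim 2(b), and let $u=s(v)$. For a cone of $d$,
\[c(f(u,v,g_d))=t(u,v)\in Z,\]
and so $g_d\notin D$. This also contradicts (\ref{split}). \hfill$\square$\par\bigskip

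\section{The supremum of the Suslin cardinals}

We can now refute $(*)$.

\bigskip
\noindent\textit{Proof of Theorem \ref{main}.} Let $A$ be given by Theorem \ref{reading}, and let $d$ be given by Theorem \ref{invariance} for $A$. Enumerate the reals recursive in $d$ as $(z_k:k<\omega)$. For $h\in\l^\omega$, let $\pi(h)$ be the real coding
\[\{(k,n):h\rest n\in X_{z_k}\}.\]
Then $\pi$ is continuous, its graph is in $\Lambda$ in the codes, and $\pi(h)=\pi(h')$ if and only if $h\equiv_dh'$. Put
\[E=\{(\pi(h),x):(h,x)\in A\}\subseteq\bR^2.\]
The set $E$ is Suslin: a witness to $(y,x)\in E$ is a sequence $h$ with $\pi(h)=y$, together with a branch of the tree for $A$ above $(h,x)$. So $E\in\Lambda$. By the choice of $d$,
\[(h,x)\in A\iff(\pi(h),x)\in E.\]
Therefore $A$ is in $\Lambda$ in the codes.

For $z\in\bR$, let $D^z_n=\{p:\langle n\rangle^\frown p\in X_z\}$. Every $\omega$-sequence of subsets of $\l^{<\omega}$ has this form. By Theorem \ref{reading}, $x\in P_\xi$ if and only if there is $z$ such that
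\begin{enumerate}
\item each $D^z_n$ is dense below $\langle\xi\rangle$, and
\item $(h,x)\in A$ for every $h\in N_{\langle\xi\rangle}$ that has an initial segment in each $D^z_n$.
\end{enumerate}
This relation between $\xi$ and $x$ is in $\Lambda$ in the codes. In other words,
\[\{(w,x):w\in C\wedge x\in P_{|w|}\}\in\Lambda.\]
Every $P_\xi$ is Wadge reducible to this set. That is impossible, because the Wadge ranks of the $P_\xi$ are cofinal in $\k$.

So $(*)$ is false. As explained in Section 1, Theorem \ref{main} follows. \hfill$\square$\par\bigskip

We close with two applications. Woodin \cite[\S 9.1]{Woodin} showed the following under $AD+DC_\bR$. Let
\[\Gamma^+=\{A\subseteq\bR:L(A,\bR)\models AD^+\}.\]
Then $L(\Gamma^+,\bR)\models AD^+$, and if $AD^+$ fails, then $L(\Gamma^+,\bR)\models AD_\bR$.

\begin{corollary}\label{theta regular} Assume $ZF+AD+DC_\bR$ and suppose $AD^+$ fails. Let $\Lambda$ be the class of Suslin sets of reals. Then $\powerset(\bR)\cap L(\Lambda,\bR)=\Lambda$, and
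\[L(\Lambda,\bR)\models AD^++AD_\bR+\text{``$\Theta$ is regular''}.\]
Moreover, $\Theta^{L(\Lambda,\bR)}$ is regular in $V$.
\end{corollary}
\begin{proof} By Theorem \ref{closure}, the supremum $\k$ of the Suslin cardinals is below $\Theta$ and is not a Suslin cardinal. By Theorem \ref{main} it is regular. Theorem \ref{facts} applies to $\Lambda$, by passing to $L(B,\bR)$ as in Section 1.

Under $AD^++AD_\bR$ every set of reals is Suslin (see \cite{Larson}), so $\powerset(\bR)\cap L(\Gamma^+,\bR)\subseteq\Lambda$. Conversely, every set in $\Lambda$ belongs to a self-justifying system $\vec A$, by clauses 1 and 2 of Theorem \ref{facts} and $DC_\bR$. By the theorem of Martin and Steel \cite{Extent}, relativized to $\vec A$, the model $L(\vec A,\bR)$ has a largest Suslin cardinal. So it satisfies $AD^+$, by Theorem \ref{closure}. Since $AD^+$ passes to inner models containing the reals, $\Lambda\subseteq\Gamma^+$.

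Thus $\Lambda=\Gamma^+=\powerset(\bR)\cap L(\Lambda,\bR)$. The $\Theta$ of this model is the supremum of the Wadge ranks of the sets in $\Lambda$, which is $\k$.
\end{proof}

\begin{corollary} Assume $ZF+AD+DC_\bR$. If no inner model containing the reals satisfies $AD_\bR+$``$\Theta$ is regular'', then $AD^+$ holds.
\end{corollary}

The singularity of $\k$ was used only in Lemma \ref{sequence}, to index the sets $P_\xi$ by an ordinal below $\k$. Under $DC_\bR$, the remaining case of Woodin's conjecture is that the supremum of the Suslin cardinals is a regular cardinal below $\Theta$.

\end{document}
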